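\documentclass[10pt]{article}
\usepackage{amsmath,latexsym,amssymb,a4}

\newcommand{\Z}{\mathbb Z}
\newcommand{\AAA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathcal R}
\newcommand{\vv}{\mathsf v}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\ind}{{\bf 1}}
\newcommand{\proof}{\paragraph{Proof}}
\newcommand{\carre}{\hfill$\Box$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Critical decay, isoperimetry and heat kernel bounds\\ near the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Short title}: Percolation clusters near the threshold.

\noindent
{\bf Abstract}: we prove that, for critical bond percolation in $\Z^d$ and in every dimension $d\ge3$, the origin is connected to distance $n$ with probability at most $n^{-c/\log\log n}$. On both sides of the critical point, the correlation length is at most $|p-p_c|^{-C\log\log(1/|p-p_c|)}$. The same quantity controls the isoperimetric constant of the infinite cluster, the decay of its heat kernel and its diffusion constant. The proofs rest on a finite size criterion which only involves the one-arm probability.

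\section{Introduction}

The results on percolation come first, and those on the random walk second. Throughout, $d\ge3$, and $c$, $C$ are positive constants that depend on $d$ only.

\subsection{Bond percolation in $\Z^d$}

Under $Q=Q_p$, the edges of $\Z^d$ are open independently with probability $p\in(0,1)$. Call $\omega$ the configuration, $\CC(x)$ the open cluster of $x$, and $\CC=\CC(0)$. Let $\theta(p)=Q[\#\CC=\infty]$ and let $p_c$ be the critical probability.

Distances and diameters refer to the sup norm $|\cdot|$. For real $r\ge0$, let
\[
\Lambda_r(x)=\{y:|y-x|\le r\},\qquad \partial\Lambda_r(x)=\{y:|y-x|=\lfloor r\rfloor\}.
\]
Let $\CC_r(x)$ be the cluster of $x$ in the restriction of $\omega$ to $\Lambda_r(x)$, and let $\AAA_r(x)$ be the event that $\CC_r(x)$ meets $\partial\Lambda_r(x)$. We omit $x$ when $x=0$, and we set $\theta_r=\theta_r(p)=Q[\AAA_r]$. Note that $\theta_r=1$ if $r<1$.

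\begin{theorem}\label{th1}
For large enough $n$, we have
\[
\theta_n(p_c)\le n^{-c/\log\log n}.
\]
\end{theorem}

For $p\ne p_c$, define
\[
\Xi=\Xi(p)=\Big(\frac{100}{|p-p_c|}\Big)^{\log\log\frac{100}{|p-p_c|}}.
\]
Let $\mathcal U_n$ be the event that $\Lambda_n$ meets an infinite cluster and that at most one cluster of the restriction of $\omega$ to $\Lambda_{2n}$ meets both $\Lambda_n$ and $\partial\Lambda_{2n}$.

\begin{theorem}\label{th2}
For all $p\neq p_c$ and all integers $n\ge\Xi^C$,
\begin{equation}\label{trunc}
Q[\AAA_n,\ \#\CC<\infty]\le\exp(-n/\Xi^{C}).
\end{equation}
If $p>p_c$, we also have
\begin{equation}\label{uniq}
Q[\mathcal U_n]\ge1-\exp(-n/\Xi^{C})
\end{equation}
for these $n$, and
\begin{equation}\label{modulus}
\theta(p)\le C\,(p-p_c)^{c/\log\log\frac{100}{p-p_c}}.
\end{equation}
\end{theorem}

\paragraph{Remarks:}
\begin{itemize}
\item power laws are known in the plane \cite{K87} and for $d\ge11$ \cite{KNa,FH}. In the other dimensions, the mere convergence $\theta_n(p_c)\to0$ remained open until 2026, see \cite{OA1,OA2}. We know of no earlier rate comparable to that of Theorem \ref{th1}.
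\item the best earlier bound we know for the correlation length in general dimension is $\exp(C|p-p_c|^{-2})$. It is due to Duminil-Copin, Kozma and Tassion \cite{DKT}, and quantifies the theorem of Grimmett and Marstrand \cite{GM}. A different proof of that theorem was recently given in \cite{DERST}.
\item one expects true power laws in both theorems. We miss them by the factor $\log\log$ in the exponent. This factor comes from union bounds over the vertices of a box in Section \ref{typical}.
\end{itemize}

\subsection{The random walk on the infinite cluster}

Let $p>p_c$. Under $P_0^\omega$, the process $(X_t,t\ge0)$ starts from $0$ and crosses each open edge adjacent to its position at rate $1/(2d)$. Given that $\CC$ is infinite, $X_t/\sqrt t$ is asymptotically Gaussian, with covariance $D(p)$ times the identity \cite{DFGW}. For $A\subset\CC$, let $\partial_\CC A$ be the set of open edges with exactly one endpoint in $A$.

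\begin{theorem}\label{th3}
For all $p>p_c$ we have $D(p)\ge\Xi^{-C}$. Moreover, $Q$ a.s. on the set $\#\CC=\infty$:
\begin{enumerate}
\item[(i)] all but finitely many finite connected subsets $A$ of $\CC$ containing $0$ satisfy
\[
\#\partial_\CC A\ge\Xi^{-C}(\#A)^{\frac{d-1}d};
\]
\item[(ii)] for large enough $t$,
\[
\sup_{y\in\CC}P_0^\omega[X_t=y]\le\frac{\Xi^C}{t^{d/2}}.
\]
\end{enumerate}
\end{theorem}

\paragraph{Remarks:}
\begin{itemize}
\item with an unspecified constant depending on $p$, (ii) is the theorem of Mathieu and Remy \cite{MR}; see also Barlow \cite{B}. For (i) with an unspecified constant, see \cite{P} and, on transitive graphs, \cite{DLRSV}. What is new here is the nearly polynomial dependence on $p-p_c$.
\item the behaviour of $D(p)$ near $p_c$ in high dimensions is studied in \cite{GHL}.
\end{itemize}

\subsection{A finite size criterion}

The three theorems will be deduced from the following one. We identify $\Z^2$ with $\Z^2\times\{0\}^{d-2}$. A rectangle of $\Z^2$ is called {\it balanced} if its side lengths are within a factor $2$ of each other.

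\begin{theorem}\label{crit}
There exist $c$, $C$ and $N_0=N_0(d)$ with the following property. Assume that $N\ge N_0$ and
\begin{equation}\label{hyp0}
\theta_N(p)\ge N^{-c/\log\log N}.
\end{equation}
Then there is an integer $S\in[1,CN]$ such that, for every balanced rectangle $\RR\ni0$ and every $\bi\in\RR$, with probability at least $1/(4N)$ an open path joins $0$ to $\Lambda_S(4S\bi)$ while staying within distance $S$ of the convex hull of $4S\RR$.
\end{theorem}

In particular, (\ref{hyp0}) implies that the origin lies in an infinite cluster of the slab $\Z^2\times[-S,S]^{d-2}$ with probability at least $1/(4N)$.

Let us explain the proof. Under (\ref{hyp0}), there is a scale $R$ just below which $\theta_r$ is almost constant. A {\it typical} point that is connected to distance $R/(\log N)^C$ is then very likely to be connected to distance $R$. This does not suffice to extend a given open path, since the points on the path need not be typical. Section \ref{typical} shows that every long open path is in fact attached to a nearby point of any prescribed, not too rare, type. The proof is an induction on scales. Section \ref{criterion} then runs a renormalization argument.

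We use a gluing inequality which is not ours, Theorem \ref{glue}. From Kozma and Nitzan \cite{KN} we also take the idea of applying it after revealing part of the configuration, and the exploration of Section \ref{renorm}. The steering by quarter faces is from \cite{GM}. The new ingredients are Lemma \ref{restart} and Proposition \ref{main}.

\section{Long paths are attached to typical points}\label{typical}

\subsection{A preliminary result}

We regard clusters as subgraphs. A function of connected subgraphs is {\it increasing} if it is non-decreasing for inclusion.

\begin{theorem}\label{glue}
Let $P$ be a product measure on the edge configurations of a finite graph, with expectation $E$. Let $o$ be a vertex, $Y$ a non-empty set of vertices, and $F\ge0$ an increasing function. Then
\[
E[F(\CC(o))]\ge P[o\lra Y]\ \min_{b\in Y}E[F(\CC(b))].
\]
\end{theorem}

When $F$ is the indicator of containing a given vertex, this was conjectured in \cite{KN}. A connection inequality of this type underlies \cite{OA1}. A complete proof is included in Appendix \ref{app-glue}.

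We shall apply the theorem to vertices $b$ whose surroundings have been revealed and found favourable. The difficulty is that what is revealed around one vertex may spoil the prospects of another. The next lemma avoids this by revealing only a sparse random family of cubes.

Fix an integer $\ell\ge1$. A {\it grid} is one of the $\ell^d$ translates of the standard partition of $\Z^d$ into cubes of $\ell^d$ vertices. These cubes are called {\it cells}. For a grid $U$, let $U(b)$ be the cell containing $b$. Conditioning on a cell means conditioning on the edges with both endpoints in it. For an event $\mathcal E$, set
\[
g(\mathcal E,b)=\ell^{-d}\sum_U P[\mathcal E\,|\,U(b)].
\]
This is a function of the edges in $\Lambda_{\ell-1}(b)$.

\begin{lemma}\label{restart}
Let $P$ be a product measure on a finite subgraph of $\Z^d$. Let $o$ be a vertex, $Z$ a set of vertices, and $H$ a set of edges, none of which lies in a box $\Lambda_{\ell-1}(b)$ with $b\in Z$. Let $F$ be an increasing $\{0,1\}$-valued function, which is allowed to depend on the configuration on $H$. For $b\in Z$, let $\mathcal E_b$ be an event on which $F(\CC(b))=1$.

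Let $k\ge1$ be an integer, $s\ge k^{-1/2}$, $m\le 1$ and $0<m'<m-2s$. Let $\XX$ be the event that $o$ is connected, without using $H$, to $k^2$ vertices $b\in Z$ which are at mutual distances at least $\ell$ and satisfy $g(\mathcal E_b,b)\ge m$. Then
\[
P[F(\CC(o))=1]\ge m'\,\frac{m-2s-m'}{1-m'}\,\Big(P[\XX]-\#Z\,e^{-2ks^2}\Big).
\]
\end{lemma}

\proof
Independently of $\omega$, choose a uniform grid $U$, and let $I$ contain each cell meeting $Z$ independently with probability $1/k$. Write $\omega_I$ for the configuration in the cells of $I$. Set
\[
V(b)=P[\mathcal E_b\,|\,\omega_I],\qquad \bar V(b)=E_{U,I}[V(b)\,|\,U(b)\in I].
\]
Thus $\bar V(b)$ is a function of the edges outside $H$.

We first show that $\bar V(b)$ is close to $g(\mathcal E_b,b)$. Colour the cells meeting $Z$ independently and uniformly with $k$ colours. Let $V_j$ be the conditional probability of $\mathcal E_b$ given $U(b)$ and the cells of colour $j$. Then $\bar V(b)$ is the average of $k^{-1}\sum_jV_j$ over grids and colourings.

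Fix a grid and a colouring. Given the edges in $U(b)$, the variables $V_1,\dots,V_k$ are independent, lie in $[0,1]$, and have mean $P[\mathcal E_b|U(b)]$. Hoeffding's lemma, followed by Jensen's inequality for the average over grids and colourings, gives
\[
E\exp\big(\lambda(g(\mathcal E_b,b)-\bar V(b))\big)\le e^{\lambda^2/(8k)}\qquad(\lambda>0).
\]
Let $\XX'$ be the part of $\XX$ on which $\bar V(b)\ge g(\mathcal E_b,b)-s$ for all $b\in Z$. It depends only on the edges outside $H$, and $P[\XX']\ge P[\XX]-\#Z\,e^{-2ks^2}$.

On $\XX'$, choose a set $X$ of $k^2$ vertices as in the definition of $\XX$, using only the edges outside $H$. These vertices lie in distinct cells of every grid. Hence $K=k^{-1}\#\{b\in X:U(b)\in I\}$ has mean $1$ and variance at most $1/k$ under $E_{U,I}$. Therefore
\[
m-s\le E_{U,I}\Big[\frac1k\sum_{b\in X}\ind_{U(b)\in I}V(b)\Big]
\le E_{U,I}\Big[K\max_XV\Big]\le E_{U,I}\Big[\max_XV\Big]+k^{-1/2}.
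\]
Let $b^*$ maximize $V$ on $X$. We have found that $E_{U,I}V(b^*)\ge m-2s$.

Now set $V^+(b)=P[\mathcal E_b\,|\,\omega_I,\omega_H]$ and $Y=\{b\in Z:V^+(b)\ge m'\}$. The choice of $b^*$ does not involve $\omega_H$, so the average of $V^+(b^*)$ over $\omega_H$ is $V(b^*)$. Since $V^+\le1$ and $o\lra b^*$, we get
\[
P[o\lra Y]\ge\frac{m-2s-m'}{1-m'}\,P[\XX'],
\]
where $P$ now includes the randomness of $U$ and $I$. Given $(U,I,\omega_I,\omega_H)$, the measure is still a product measure, and $Y$ and $F$ are fixed. Theorem \ref{glue} thus yields $P[F(\CC(o))=1]\ge m'P[o\lra Y]$.
\carre

\subsection{Choice of the scale}

Let $\eta\in(0,1]$; its value will be chosen in Section \ref{criterion} and will depend on $d$ only. Set
\[
L=2\lceil\log N\rceil,\qquad \epsilon=N^{-4d}.
\]
Until the end of Section \ref{criterion}, we assume that $N$ is large, independently of $p$, and that
\begin{equation}\label{hyp}
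\theta_N\ge\exp\Big(-\frac{\eta\log N}{4\log L}\Big).
\end{equation}
This follows from (\ref{hyp0}) with $c=\eta/8$, and it implies that $\theta_N\ge1/N$.

For $r\le N$, let $\vv(r)$ be the largest integer $v$ such that
\[
Q[\AAA_r,\ \#\CC_r<v]\le\epsilon .
\]
The function $\vv$ is non-decreasing. Since $\theta_r>\epsilon$, we have $1\le\vv(r)\le\#\Lambda_r$.

\begin{lemma}\label{scale}
There is a power $R$ of $L$, with $\sqrt N/L\le R\le N$, such that the following holds with $r_i=RL^{-i}$ and $\vartheta=\theta_R$. For every integer $i\ge0$,
\begin{equation}\label{reg}
\theta_{r_i}\le e^{\eta i}\vartheta,\qquad \vv(R)\le L^{8di}\,\vv(r_i).
\end{equation}
\end{lemma}

\proof
Let $n=\lfloor\log N/\log L\rfloor$. For integers $j\le n$, put
\[
\Psi(j)=\frac1\eta\log\frac1{\theta_{L^j}}+\frac{\log\vv(L^j)}{8d\log L}.
\]
Both terms are non-negative and non-decreasing in $j$, and $\Psi(n)\le\log N/(2\log L)$. Let $j^*\le n$ minimize $\Psi(j)-j$, and take $R=L^{j^*}$. Then $\Psi(j^*)-\Psi(j^*-i)\le i$, which gives (\ref{reg}). Also $j^*\ge n-\Psi(n)$, which gives the lower bound on $R$.
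\carre

\medskip
Given an event $G$, call $x$ a {\it $G$-point} if the configuration translated by $-x$ belongs to $G$. Set
\[
B=960d+3,\qquad T=60B.
\]

\begin{proposition}\label{main}
The following statement holds for every integer $i\ge1$.

\smallskip\noindent
$({\rm H}_i)$ Let $r=r_{2Ti}$ and $w=r_{Ti}$. If $G$ depends only on the edges in $\Lambda_r$ and $Q[G\cap\AAA_w]\ge L^{-i}\vartheta$, then
\[
Q[\AAA_w,\ \CC_w\hbox{ contains no $G$-point}]\le\epsilon.
\]
\end{proposition}

If $r_{2Ti}<1$, then $\Lambda_r$ contains no edge. In that case $G$ is the sure event and $({\rm H}_i)$ is trivial. It therefore suffices to prove that $({\rm H}_{Bi})$ implies $({\rm H}_i)$ when $r_{2Ti}\ge1$. For the rest of this section we fix such an $i$, write $r=r_{2Ti}$, and assume $({\rm H}_{Bi})$.

\subsection{Repeated attempts}

\begin{lemma}\label{attempts}
Let $a$ be an integer with $i\le a\le Bi-1$, and let $\sigma\ge L^{15Bi}r$ be a power of $L$. Put $\rho=L\sigma$ and $W=L^{7a}\rho$, and assume that $W\le R$.
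\begin{enumerate}
\item[(i)] If $v$ is an integer and $Q[\AAA_\rho,\ \#\CC_\rho\ge v]\ge L^{-a}\vartheta$, then $\vv(W)\ge v$.
\item[(ii)] If $G$ depends only on the edges in $\Lambda_r$ and
\[
Q[\CC_{8\sigma}\hbox{ contains a $G$-point $y$ with }|y|\ge\sigma]\ge4dL^{-a}\vartheta,
\]
then $Q[\AAA_W,\ \CC_W\hbox{ contains no $G$-point}]\le\epsilon$.
\end{enumerate}
\end{lemma}

\proof
Put
\[
w=r_{TBi},\qquad\ell=\max(1,r_{2TBi}),\qquad m=L^{-2a},\qquad k=L^{6a}.
\]
Note that $w\le r$, $\ell\le r$ and $40rk^2\le\sigma$.

Fix $z\in\partial\Lambda_{W/2}$, and an index $j_0$ with $|z_{j_0}|=W/2$. Consider the $4d$ linear forms $\varphi(x)=\pm x_{j_0}\pm x_j/2$, where $1\le j\le d$. Each of them satisfies
\[
|\varphi(x)|\le\tfrac32|x|,\qquad|\varphi(z)|\ge W/4 .
\]
Moreover, if $|y|\ge\sigma$, then one of them satisfies $\varphi(y)\ge\sigma/2$.

In case (i), take any of these forms, and let $\mathcal E=\AAA_\rho\cap\{\#\CC_\rho\ge v\}$. In case (ii), choose $\varphi$ so that
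\[
\mathcal E=\{\CC_{8\sigma}\hbox{ contains a $G$-point $y$ with }\varphi(y)\ge\sigma/2\}
\]
has probability at least $L^{-a}\vartheta$. In both cases, $\mathcal E$ depends only on the edges in $\Lambda_\rho$, is contained in $\AAA_r$, and satisfies $Q[\mathcal E]\ge L^{-a}\vartheta$. Let $\mathcal E_b$ be its translate to the vertex $b$.

\paragraph{First step: favourable vertices.}
Let $G'=\{g(\mathcal E,0)\ge m\}$, with $g$ computed under $Q$. This event depends only on the edges in $\Lambda_{r_{2TBi}}$. Let $r'=r_{2TBi+1}$. At least half of the grids satisfy $\Lambda_{r'}\subset U(0)$. For such a grid, $Q[\mathcal E|U(0)]$ vanishes outside $\AAA_{r'}$, and therefore
\[
Q\big[\mathcal E,\ Q[\mathcal E|U(0)]<4m\big]\le4m\,\theta_{r'}.
\]
Outside $G'$, the inequality $Q[\mathcal E|U(0)]<4m$ holds for at least half of these grids. By Markov's inequality and (\ref{reg}),
\[
Q[\mathcal E\setminus G']\le8m\,\theta_{r'}\le8e^{3TBi}L^{-2a}\vartheta\le\tfrac12L^{-a}\vartheta .
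\]
Hence $Q[G'\cap\AAA_w]\ge L^{-Bi}\vartheta$, and $({\rm H}_{Bi})$ gives, for every $x$,
\begin{equation}\label{seeds}
Q[\AAA_w(x),\ \CC_w(x)\hbox{ contains no $G'$-point}]\le\epsilon.
\end{equation}

\paragraph{Second step: one attempt.}
Let $o$ be whichever of $0$ and $z$ has the smaller value of $\varphi$, and put $\psi(x)=\varphi(x-o)$. Let $\Gamma_t$ be the graph induced on $\Lambda_W\cap\{\psi\le t\}$, and let $\mathcal F_t$ be the $\sigma$-field generated by its edges. We define two events of $\mathcal F_t$:
\begin{itemize}
\item $\mathcal D_t$: an open path in $\Lambda_{W/2}\cap\{\psi\le t\}$ joins $o$ to $\{\psi>t-2\}$;
\item $\mathcal S_t$: the cluster of $o$ in $\Gamma_t$ has at least $v$ vertices, in case (i); it contains a $G$-point $y$ with $\Lambda_r(y)\subset\Gamma_t$, in case (ii).
\end{itemize}
We claim that, for $t\ge0$ and $t'=t+10\rho$,
\begin{equation}\label{one}
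Q[\mathcal S_{t'}\,|\,\mathcal F_t]\ge\frac{m^2}8\Big(Q[\mathcal D_{t'}\,|\,\mathcal F_t]-\frac14\Big).
\end{equation}

We apply Lemma \ref{restart} on $\Gamma_{t'}$, to the product measure $P=Q[\,\cdot\,|\mathcal F_t]$. Put $u=t+4\rho$ and $\kappa=13rk^2$, and let
\[
Z=\{b\in\Lambda_{W/2+r}:u\le\psi(b)\le u+\kappa\}.
\]
Let $H$ consist of the edges of $\Gamma_{t'}$ with an endpoint in $\{\psi>u+\kappa+2r\}$. For $b\in Z$, the box $\Lambda_\rho(b)$ lies in $\Gamma_{t'}$ and is disjoint from $\Gamma_t$. Thus $g(\mathcal E_b,b)\ge m$ exactly when $b$ is a $G'$-point.

In case (i), let $F$ be the indicator of having at least $v$ vertices. In case (ii), let $F$ be the indicator of containing a $G$-point $y$ such that all edges of $\Lambda_r(y)$ are in $H$. This is an increasing function determined by the configuration on $H$. Since $\sigma/2-\frac32r>\kappa+2r$, the event $\mathcal E_b$ implies $F(\CC(b))=1$. In both cases, $F(\CC(o))=1$ implies $\mathcal S_{t'}$.

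Suppose that $\mathcal D_{t'}$ occurs, and fix a path realizing it. For $1\le j\le k^2$, let $x_j$ be its first vertex with $\psi(x_j)\ge u+10rj$. Then $\AAA_w(x_j)$ occurs. If each $\CC_w(x_j)$ contains a $G'$-point $b_j$, then the $b_j$ lie in $Z$, are at mutual distances at least $3r$, and are connected to $o$ outside $H$. So $\XX$ occurs. The events in (\ref{seeds}) for $x\in Z$ are independent of $\mathcal F_t$, and hence
\[
P[\XX]\ge P[\mathcal D_{t'}]-\epsilon\,\#\Lambda_N .
\]
Take $s=m/8$ and $m'=m/2$. Then $s\ge k^{-1/2}$ and $2ks^2\ge L^2/32$. Both $\epsilon\,\#\Lambda_N$ and $\#Z\,e^{-2ks^2}$ are at most $1/8$, and Lemma \ref{restart} gives (\ref{one}).

\paragraph{Third step: many attempts.}
Distinguishing whether $Q[\mathcal D_{t'}|\mathcal F_t]\le1/2$ or not, we deduce from (\ref{one}) that
\[
Q[\mathcal D_{t'}\setminus\mathcal S_{t'}\,|\,\mathcal F_t]\le1-m^2/32 .
\]
Suppose that $0\lra z$ in $\Lambda_{W/2}$, and that $\CC_W$ has fewer than $v$ vertices (case (i)) or no $G$-point (case (ii)). Since $10\rho L^{6a}\le W/4$, the event $\mathcal D_t\setminus\mathcal S_t$ then occurs for all $t=10\rho j$ with $1\le j\le L^{6a}$. This has probability at most $\exp(-L^{2a}/32)$. Summing over $z$, we get at most $\#\Lambda_N\exp(-L^2/32)\le\epsilon$.
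\carre

\subsection{Proof of Proposition \ref{main}}

Let $G$ be as in $({\rm H}_i)$. We check the assumption of Lemma \ref{attempts} (ii) by moving the origin from a $G$-point to a distant vertex of the same cluster. This requires two-sided control of the volume.

Consider the scales $\sigma_j=L^{15(B+j)i}r$, for $0\le j\le B$. They are at most $R$, so (\ref{reg}) gives $\vv(\sigma_B)/\vv(\sigma_0)\le L^{16dTi}=L^{960dBi}$. Hence there is $j<B$ such that
\begin{equation}\label{doubling}
\vv(\sigma_{j+1})\le L^{960di}\,\vv(\sigma_j).
\end{equation}
Put $\sigma=\sigma_j$, $\rho=L\sigma$ and $v^+=\vv(\sigma_{j+1})$. For every $a\le Bi$ we have $L^{7a}\rho\le L^{60Bi}r=r_{Ti}$.

Since $L^{14i}\rho\le\sigma_{j+1}$, Lemma \ref{attempts} (i) with $a=2i$ and $v=v^++1$ shows that
\[
Q[\AAA_\rho,\ \#\CC_\rho>v^+]<L^{-2i}\vartheta .
\]
For the lower bound, note that on $\AAA_\rho$ there is a vertex $x\in\CC_{3\sigma}\cap\partial\Lambda_{3\sigma}$, and $\AAA_\sigma(x)$ occurs. Except on an event of probability $\epsilon\,\#\Lambda_N$, every such $x$ satisfies $\#\CC_\sigma(x)\ge\vv(\sigma)$.

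Now $L^{-i}\vartheta\ge N^{-2}$, because $L^{2Ti}\le R\le N$. The following event $\mathcal G$ therefore has probability at least $\frac12L^{-i}\vartheta$:
\begin{quote}
$G$ occurs, $\#\CC_\rho\le v^+$, and $\CC_{4\sigma}$ has at least $\vv(\sigma)$ vertices at distance at least $\sigma$ from the origin.
\end{quote}

Let every $\mathcal G$-point $y$ send a unit mass to each vertex of $\CC_{4\sigma}(y)$ at distance at least $\sigma$ from $y$. The mean mass sent by the origin is at least $\vv(\sigma)Q[\mathcal G]$. By translation invariance, so is the mean mass that it receives. If the origin receives mass from $y$, then all the vertices that send it mass belong to $\CC_{8\sigma}\subset\CC_\rho(y)$. There are thus at most $v^+$ of them. Using (\ref{doubling}), we obtain
\begin{align*}
Q[\CC_{8\sigma}\hbox{ contains a $G$-point $y$ with }|y|\ge\sigma]
&\ge\frac{\vv(\sigma)}{v^+}\,Q[\mathcal G]\\
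&\ge\tfrac12L^{-(960d+1)i}\vartheta\ \ge\ 4dL^{-(B-1)i}\vartheta .
\end{align*}
Lemma \ref{attempts} (ii) applies with $a=(B-1)i$. Since $W\le r_{Ti}$, its conclusion implies $({\rm H}_i)$.
\carre

\section{The finite size criterion}\label{criterion}

\subsection{One step}

A {\it quarter face} is a set obtained from $\{x\in\Lambda_R:x_1=R,\ x_j\ge0\hbox{ for }j\ge2\}$ by a symmetry of the cube. There are $n_d=d2^d$ of them, and they cover $\partial\Lambda_R$. Put $h=R/L$. We write $o\leadsto A$ if the cluster of $o$ meets $A$ and has diameter at least $R$.

\begin{lemma}\label{step}
For every $\delta\in(0,1/4)$ there is $\eta>0$ such that the following holds under (\ref{hyp}), for $N$ large. Let $P$ be a product measure on a finite subgraph $\Gamma$ of $\Z^d$, let $o$ be a vertex, and let $A$, $A'$ be sets of vertices, with $A$ of diameter at most $20R$. Assume that, for each $x\in A$:
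\begin{itemize}
\item $\Gamma$ contains $\Lambda_{2R}(x)$, and the edges of this box have parameter $p$;
\item there is a quarter face $f$ such that $\Lambda_h(x)+f\subset A'$.
\end{itemize}
Then
\[
P[o\leadsto A']\ge(1-3\delta)\,P[o\leadsto A]-N^{-2}.
\]
\end{lemma}

\proof
Let $\ell=r_{2T}$, $w=r_T$, $r'=r_{2T+1}$ and $\gamma=(2T+1)\eta$. For a quarter face $f$, let $\mathcal E^f$ be the event that $\CC_R$ meets $f$, and let $G^f=\{g(\mathcal E^f,0)\ge1-\delta^2\}$. We first check that $({\rm H}_1)$ applies to $G^f$.

Let $\mathcal F$ be generated by the edges in $\Lambda_{r'}$. By (\ref{reg}), $\theta_{r'}-\theta_R\le\gamma\theta_{r'}$. Hence $Q[\AAA_R|\mathcal F]\ge1-2\gamma$ with probability at least $\theta_{r'}/2\ge\vartheta/2$. When this happens, Harris' inequality shows that
\[
Q[\mathcal E^f|\mathcal F]\ge1-(2\gamma)^{1/n_d}
\]
for at least one $f$. By symmetry, for each given $f$, the event $\mathcal B^f\in\mathcal F$ that both inequalities hold has probability at least $\vartheta/(2n_d)$.

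All but a fraction $2d/L$ of the grids satisfy $\Lambda_{r'}\subset U(0)$. Thus, on $\mathcal B^f$, the conditional mean of $1-g(\mathcal E^f,0)$ given $\mathcal F$ is at most $(2\gamma)^{1/n_d}+2d/L$. For $\eta$ small and $N$ large, this is at most $\delta^2/4$, and also $2\gamma\le1/4$. Then $Q[G^f\cap\AAA_R|\mathcal F]\ge1/2$ on $\mathcal B^f$. So $Q[G^f\cap\AAA_w]\ge\vartheta/L$, and $({\rm H}_1)$ applies.

Now use Lemma \ref{restart} with
\[
Z=A+\Lambda_h,\quad H=\emptyset,\quad k=L^2,\quad m=1-\delta^2,\quad s=\delta^2/2,\quad m'=1-\delta .
\]
Let $F$ be the indicator of meeting $A'$ and having diameter at least $R$, and let $\mathcal E_b=\{F(\CC_R(b))=1\}$.

If $o\leadsto A$, then the cluster of $o$ contains a path from some $x\in A$ to $\partial\Lambda_h(x)$. Let $f$ be a quarter face associated with $x$. Take vertices $x_j$ on the path with $|x_j-x|=4wj$, for $1\le j\le k^2$; note that $(4k^2+1)w\le h$. By $({\rm H}_1)$, except on an event of probability $n_d\,\epsilon\,\#Z$, each $\CC_w(x_j)$ contains a $G^f$-point $b_j$. These points lie in $\Lambda_h(x)$ and are at mutual distances at least $\ell$. Since $b_j+f\subset A'$, we have $g(\mathcal E_{b_j},b_j)\ge m$. So $\XX$ occurs.

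Finally, the prefactor in Lemma \ref{restart} is $(1-\delta)(1-2\delta)\ge1-3\delta$. Since $\#Z\le(23N)^d$, the two error terms add up to less than $N^{-2}$.
\carre

\subsection{Renormalization}\label{renorm}

We now prove Theorem \ref{crit}. Fix $\delta_0>0$ so small that, for site percolation of density $1-10\delta_0$ in any balanced rectangle, any two sites are connected with probability at least $1/2$. Such a $\delta_0$ exists by the usual contour argument. Then choose $M$, $n_*$ and $\delta$ with
\[
(1-\delta_0/2)^{M-1}\le\delta_0,\qquad n_*=30M+4d,\qquad 3\delta n_*\le\delta_0/4 .
\]
Take $\eta$ as in Lemma \ref{step}, and $N$ so large that $n_*h\le R$ and $n_*N^{-2}\le\delta_0/(4N)$. Put $S=10MR$.

\paragraph{Two moves.}
Let $A$ be a box with centre $z$ and half-widths $a_j\in[R,10R]$. For $x\in A$, choose a quarter face in a coordinate direction $e$, with its other coordinates pointing from $x$ towards $z$. We see that in Lemma \ref{step} one may take for $A'$ either of the following:
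\begin{itemize}
\item the box with centre $z+Re$ and half-widths $a_j+h$;
\item the box with centre $z$ in which one half-width $a_j$ is replaced by $\max(a_j-R,R)+h$, and the others are increased by $h$.
\end{itemize}
For the second choice, the direction $e$ also points towards $z$.

Iterating at most $n_*$ times, we get
\begin{equation}\label{move}
P[o\leadsto A']\ge(1-\delta_0/4)\,P[o\leadsto A]-\delta_0/(4N)
\end{equation}
in the two situations below. Here $z'=z+nRe$ with $0\le n\le30M$.
\begin{enumerate}
\item[(a)] $A=\Lambda_{2R}(z)$, $A'=\Lambda_{3R}(z')$, and all edges within distance $5R$ of the segment $[z,z']$ are present with parameter $p$.
\item[(b)] $A=\Lambda_{5R}(z)$, $A'=\Lambda_{2R}(z')$, and all edges within distance $8R$ of $[z,z']$ are present with parameter $p$.
\end{enumerate}
In (b), one first shrinks each half-width four times, and then translates.

\paragraph{The exploration.}
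To a site $\bi\in\RR$ we attach the box $B_\bi=\Lambda_S(4S\bi)$ and the target $A_\bi=\Lambda_{2R}(4S\bi)$. If $\bj=\bi+e\in\RR$, the {\it corridor} from $\bi$ to $\bj$ consists of the edges of $\Lambda_S(4S\bi+2Se)$ which are in neither $B_\bi$ nor $B_\bj$. The edge sets of the boxes and of the corridors between distinct pairs of sites are disjoint.

In this corridor, the {\it depth} of $x$ is $(x-4S\bi)\cdot e$. For $1\le j\le M$, the $j$-th {\it layer} consists of the edges of the corridor whose endpoints have depth at most $S+20Rj$, and which are not in an earlier layer. Put $z_j=4S\bi+(S+20Rj-10R)e$.

At any stage, let $\Phi(\bi,\bj)$ be the set of unrevealed edges of this corridor and of $B_\bj$. Call $(\bi,\bj)$ {\it ready} if, given the revealed edges, the probability that $0\leadsto A_\bj$ using only the revealed edges and $\Phi(\bi,\bj)$ is at least $1-\delta_0$. A pair remains ready when edges outside $\Phi(\bi,\bj)$ are revealed.

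We examine the origin first. Afterwards, as long as possible, we examine a new site $\bi$ which has an already examined good neighbour $\bi'$. The pair $(\bi',\bi)$ will be ready at that time. The examination goes as follows.

First reveal $\Phi(\bi',\bi)$, or $B_0$ if $\bi=0$. Let $\mathcal K$ be the set of all edges revealed so far. Then treat each unexamined neighbour $\bj\in\RR$ of $\bi$; the corridor from $\bi$ to $\bj$ is still unrevealed. For $j<M$, let $\mathcal T_j$ be the event that $0\leadsto\Lambda_{5R}(z_j)$ using $\mathcal K$ and the first $j$ layers. Let $Y_j$ be its conditional probability given $\mathcal K$ and the first $j-1$ layers. Reveal the layers in order, and {\it stop} just before layer $j$ if $Y_j\ge1-\delta_0/2$.

If we stop, then (\ref{move}) in situation (b), from $z_j$ to $4S\bj$, shows that $(\bi,\bj)$ is ready. The site $\bi$ is declared {\it good} if $0\leadsto A_\bi$ using $\mathcal K$, and if we stop in each of these corridors. The edges of $\Phi(\bi,\bj)$ are not revealed until $\bj$ is examined, so readiness is preserved as required.

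\paragraph{Probability of being good.}
Condition on everything revealed before the examination of $\bi$. Let $\pi$ be the probability that $0\leadsto A_\bi$ using $\mathcal K$. Then $\pi\ge1-\delta_0$ if $\bi\ne0$, and $\pi\ge\theta_R\ge1/N$ if $\bi=0$.

Fix one of the corridors. Let $\mathcal T$ be the event that $0\leadsto\Lambda_{3R}(z_M)$ using $\mathcal K$ and the edges within distance $5R$ of the segment $[4S\bi,z_M]$. By (\ref{move}) in situation (a), $\mathcal T$ has probability at least $(1-\delta_0/2)\pi$. Stopping a path at its first visit to the depth of $z_j$ in the corridor, we see that $\mathcal T\subset\mathcal T_j$ for all $j<M$.

Given $\mathcal K$, the probability that all the $\mathcal T_j$ occur while all the $Y_j$ are smaller than $1-\delta_0/2$ is at most $(1-\delta_0/2)^{M-1}\le\delta_0$. For $\bi\ne0$, the probability of not stopping is therefore at most $3\delta_0$. There are at most three corridors, so $\bi$ is good with probability at least $1-10\delta_0$.

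For $\bi=0$, the event $\mathcal T$ is contained in $\{0\leadsto A_0\hbox{ in }B_0\}$, which is determined by $\mathcal K$. The probability that the latter event occurs and that we do not stop is thus at most $2\delta_0\pi$. So the origin is good with probability at least $(1-8\delta_0)\pi\ge1/(2N)$.

Given that the origin is good, the set of good sites dominates the cluster of the origin for site percolation of density $1-10\delta_0$ in $\RR$, by the standard sequential coupling. Hence each $\bi\in\RR$ is good with probability at least $1/(4N)$. For a good site $\bi$, the origin is connected to $A_\bi$ inside the boxes and corridors. This proves Theorem \ref{crit}.
\carre

\section{Proofs of the theorems}

\subsection{At and below the critical point}

If $p<p_c$, Theorem \ref{crit} shows that (\ref{hyp0}) fails for every $N\ge N_0$. Since $\theta_N$ is continuous in $p$, Theorem \ref{th1} follows.

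For $p>p_c$, the monotone coupling gives $\theta(p)\le\theta_n(p_c)+Cn^d(p-p_c)$. Taking $n=\lceil(p-p_c)^{-1/(2d)}\rceil$ proves (\ref{modulus}).

We record an elementary fact. Put $t=\log(100/|p-p_c|)$, so that $\Xi=t^t$. Given $c$ and $C'$, if $C$ is large enough, then $n=\lceil\Xi^C\rceil$ satisfies
\begin{equation}\label{elem}
n^{c/\log\log n}\ge e^{C't}.
\end{equation}

Let $p<p_c$, and let $g_p(n)$ be the probability that $0$ is connected to $\ell^1$-distance $n$. Menshikov's inequality \cite[Section 5.2]{G} states that
\[
g_p(n)\le g_{p_c}(n)\exp\Big(-(p_c-p)\Big[\frac n{\sum_{j=0}^ng_{p_c}(j)}-1\Big]\Big).
\]
By Theorem \ref{th1}, the sum is at most $n^{1-c/\log\log n}$ for large $n$, with a new value of $c$. Using (\ref{elem}), we get $\theta_n(p)\le g_p(n)\le n^{-2d}$ for $n=\lceil\Xi^C\rceil$. The BK inequality gives $\theta_{jn}\le(\#\partial\Lambda_n\,\theta_n)^j\le e^{-j}$. This proves (\ref{trunc}) for $p<p_c$.

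\subsection{Above the critical point}

Let $p>p_c$. We have $\theta(p)\ge p-p_c$, see \cite{DT}. By (\ref{elem}), assumption (\ref{hyp0}) holds with $N=\lceil\Xi^C\rceil$. Let $S\le CN$ be given by Theorem \ref{crit}.

The slabs $\Z^2\times[-S,S]^{d-2}+3Sje_3$ are disjoint. In each of them, the point $3Sje_3$ is in an infinite cluster with probability at least $1/(4N)$. Hence
\begin{equation}\label{exist}
Q[\Lambda_n\hbox{ meets no infinite cluster}]\le\big(1-\tfrac1{4N}\big)^{n/(3S)}.
\end{equation}

Next we claim that, for $t\ge S$ and $x,y\in\partial\Lambda_t$,
\begin{equation}\label{shell}
Q[x\lra y\hbox{ in }\Lambda_{t+40S}\setminus\Lambda_{t-1}]\ge N^{-C}.
\end{equation}
Put $t'=t+20S$. Apply (\ref{wall}) of Appendix \ref{app-two} in a box of radius $20S$ lying on the outer side of a face that contains $x$. It joins $x$ to some fixed point of $\partial\Lambda_{t'}$ inside the shell, with probability at least $N^{-C}$. The same holds for $y$. Any two points of $\partial\Lambda_{t'}$ are linked by at most $3d$ axis-parallel segments, each lying in a face. By Harris' inequality, it suffices to connect the endpoints $a$, $b$ of one such segment.

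Since $d\ge3$, the face contains a coordinate plane through $a$ and $b$. The sites $\bi$ of this plane with $a+4S\bi\in\Lambda_{t'}$ form a balanced rectangle, and one of them satisfies $|a+4S\bi-b|\le4S$. By Theorem \ref{crit}, there is a point $z\in\Lambda_{5S}(b)$ to which $a$ is connected, within distance $S$ of $\partial\Lambda_{t'}$, with probability at least $1/(4N\#\Lambda_S)$. By (\ref{two}), $b\lra z$ in $\Lambda_{10S}(b)$ with probability at least $N^{-C}$. This proves (\ref{shell}).

Fix $x,y\in\Lambda_n$, with $n\ge S$. For $t=n,\,n+41S,\,n+82S,\dots$, reveal the edges with an endpoint in $\Lambda_{t-1}$. If both $x$ and $y$ have reached $\partial\Lambda_t$, then by (\ref{shell}) they become connected at the next stage with conditional probability at least $N^{-C}$. The probability that two distinct clusters of $\Lambda_{2n}$ meet both $\Lambda_n$ and $\partial\Lambda_{2n}$ is therefore at most
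\[
(\#\Lambda_n)^2\,(1-N^{-C})^{\lfloor n/(41S)\rfloor}.
\]
Together with (\ref{exist}), this proves (\ref{uniq}). On $\mathcal U_n\cap\AAA_{2n}$ the cluster $\CC$ is infinite, and (\ref{trunc}) follows. The proof of Theorem \ref{th2} is complete.
\carre

\subsection{Isoperimetry and the random walk}

Let $m=\lceil\Xi^C\rceil$. Call $z\in m\Z^d$ {\it white} if $\Lambda_m(z)$ is connected to $\partial\Lambda_{20m}(z)$, and if only one cluster of $\Lambda_{10m}(z)$ meets both $\Lambda_{5m}(z)$ and $\partial\Lambda_{10m}(z)$. Denote that cluster by $K_z$. It meets $\Lambda_m(z)$. If $z$ and $z'$ are neighbouring white sites, then $K_z$ and $K_{z'}$ intersect.

These events have a bounded range of dependence on $m\Z^d$. By (\ref{uniq}) and \cite{LSS}, for $C$ large the white sites dominate a Bernoulli site percolation whose density is as close to $1$ as we wish, uniformly in $p$.

\paragraph{The isoperimetric inequality.}
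Let $A\ni0$ be a finite connected subset of the infinite cluster. Put
\[
\tilde A=\{z\in m\Z^d:\Lambda_m(z)\cap A\ne\emptyset\}.
\]
This set is connected in $m\Z^d$, and $\#\tilde A\ge\#A/(2m+1)^d$. Its exterior vertex boundary $\Pi$ surrounds the origin and has at least $c(\#\tilde A)^{(d-1)/d}$ elements. It is $*$-connected, see \cite{T}.

There are at most $e^{Cs}$ such boundaries of size $s$. By the Borel-Cantelli lemma, $Q$ a.s., at least half of the sites of $\Pi$ are white whenever $\#\Pi$ is large enough.

Let $z\in\Pi$ be white. Then $\Lambda_m(z)$ contains no vertex of $A$, so $K_z$ has a vertex outside $A$. On the other hand, $\Lambda_{2m}(z)$ contains a vertex of $A$. This vertex is in the infinite cluster, and hence in $K_z$. Thus $K_z$ contains an edge of $\partial_\CC A$. Each edge is obtained from at most $21^d$ sites $z$, and so
\[
\#\partial_\CC A\ge c\,m^{1-d}(\#A)^{\frac{d-1}d}.
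\]
This proves (i).

\paragraph{The diffusion constant.}
For a bounded measurable function $f$ of the configuration, put $u(x)=x_1+f(\omega(x+\cdot))$. The variational formula of \cite{DFGW} reads
\[
d\,\theta(p)\,D(p)=\inf_f\ E_Q\Big[\ind_{\#\CC=\infty}\sum_{j=1}^d\omega(0,e_j)\big(u(e_j)-u(0)\big)^2\Big].
\]
Apply Kesten's theorem \cite[Theorem 11.1]{K82} in each plane of $m\{0,\dots,n\}^d$ parallel to the first two axes. With probability tending to $1$ as $n\to\infty$, there are at least $cn^{d-1}$ disjoint white paths crossing this cube in the first direction.

Following the clusters $K_z$, we obtain as many open self-avoiding paths, along each of which $x_1$ increases by at least $(n-2)m$. Each edge is used by at most $21^d$ of them. By (\ref{trunc}), they all lie in the infinite cluster with probability tending to $1$.

Sum over the open edges of the infinite cluster in $\Lambda_{2nm}$. For $n$ large, the paths give $\sum|\nabla u|\ge cn^dm$. The Cauchy-Schwarz inequality then gives
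\[
\sum|\nabla u|^2\ge c\,(nm)^d\,m^{2-2d}.
\]
Taking expectations and dividing by the volume, we get $D(p)\ge c\,m^{2-2d}\ge\Xi^{-C}$.

\paragraph{The heat kernel.}
The local limit theorem of Barlow and Hambly \cite{BH} holds uniformly in space. It shows that, $Q$ a.s. on $\#\CC=\infty$,
\[
\lim_{t\to\infty}\ t^{d/2}\sup_{y\in\CC}P_0^\omega[X_t=y]=\frac1{\theta(p)\,(2\pi D(p))^{d/2}}.
\]
Since $\theta(p)\ge p-p_c\ge1/\Xi$, statement (ii) follows. This ends the proof of Theorem \ref{th3}.
\carre

\appendix
\section*{Appendix}

\section{The gluing inequality}\label{app-glue}

We prove Theorem \ref{glue}. We claim no originality for the statement, nor for the plan of the proof: ordering the vertices of $Y$, weighting them through a triangular system, and resampling clusters as in \cite{BHK}. These follow our recollection of the 2026 solutions of the conjecture of \cite{KN}, see \cite{OA1}.

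By continuity, we may assume that all edge parameters lie in $(0,1)$. We may also assume that $o\notin Y$. Write $Y=\{1,\dots,n\}$ and $\CC^k=\CC(k)$. Let $D_k$ be the event that $k$ is connected to none of $1,\dots,k-1$, and let $\mu_k$ be the expectation given $D_k$. Let $\mathcal K_k$ be the family of connected subgraphs that contain $k$ and avoid $1,\dots,k-1$.

Define $\lambda_n,\dots,\lambda_1$ successively by requiring that
\[
\rho_k(K)=\ind_{o\in K}-\sum_{j\ge k}\lambda_j\ind_{j\in K}
\]
satisfy $\mu_k[\rho_k(\CC^k)]=0$. We show by downward induction on $k$ that
\begin{equation}\label{claim}
\lambda_k\ge0,\qquad\mu_k[\rho_k(\CC^k)F(\CC^k)]\ge0\quad\hbox{for every $F$ increasing on }\mathcal K_k .
\end{equation}
This is enough. Indeed, each cluster meeting $Y$ equals $\CC^k$ for exactly one $k$ such that $D_k$ occurs. Hence
\[
\sum_kE[\rho_k(\CC^k)F(\CC^k);D_k]=E[F(\CC(o));o\lra Y]-\sum_j\lambda_jE[F(\CC^j)].
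\]
The left side is non-negative by (\ref{claim}). It vanishes for $F=1$, which gives $\sum_j\lambda_j=P[o\lra Y]$.

Assume (\ref{claim}) for all $j>k$. Put $\rho(K)=\ind_{o\in K}-\sum_{j>k}\lambda_j\ind_{j\in K}$, so that $\mu_k[\rho(\CC^k)]=\lambda_k$. Let $W$ be the set of vertices connected to $\{1,\dots,k-1\}$. Write $\omega\setminus K$ for the configuration in which the vertices of $K$ are deleted, and $W_K$ for the set $W$ in that configuration. For a fixed set $W'\not\ni k$, let $m(W')=E[F(\CC^k(\omega\setminus W'))]$. We first prove that
\begin{equation}\label{delta}
E\big[(F(\CC^k)-m(W))\,\rho(\CC^k);\,D_k\big]\ge0 .
\end{equation}

Let $W^+$ be the union of the clusters $\CC^j$ with $j\ge k$ and $j\notin W$. On $D_k$, it is the disjoint union of $\CC^k$ and of the $\CC^j$ with $j>k$ for which $D_j$ occurs. Thus
\[
\rho(\CC^k)=\ind_{o\in W^+}-\sum_{j>k}\lambda_j\ind_{j\notin W}-\sum_{j>k}\ind_{D_j}\rho_j(\CC^j).
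\]
Given $W$, the edges not incident to $W$ have their original law. The first term then contributes a non-negative amount to (\ref{delta}), by Harris' inequality. The second term contributes zero.

For the last sum, condition on $\CC^j=K\in\mathcal K_j$. The contribution of the index $j$ is $E[\rho_j(\CC^j)\Phi(\CC^j);D_j]$, where
\begin{align*}
\Phi(K)&=E\big[\ind_{k\notin W_K}\big(m(W_K)-F(\CC^k(\omega\setminus K))\big)\big]\\
&=E\big[\ind_{k\notin W_K}\big(F(\CC^k(\omega\setminus W_K))-F(\CC^k(\omega\setminus K))\big)\big].
\end{align*}
The second equality holds because the value of $W_K$ is determined by the edges incident to it.

When $k\notin W_K$, we have $\CC^k(\omega\setminus K)\subset\CC^k(\omega\setminus W_K)$, so the last difference is non-negative. When $K$ grows, $W_K$ shrinks, and both the indicator and the difference increase. Thus $\Phi$ is increasing on $\mathcal K_j$. The contribution of $j$ is non-negative by the induction hypothesis, and (\ref{delta}) is proved.

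Define $\mathcal TF(K)=E[m(W_K)]=\mu_k[m(W)\,|\,\CC^k=K]$. This is again increasing on $\mathcal K_k$. Inequality (\ref{delta}) says that $\mu_k[\rho F]\ge\mu_k[\rho\,\mathcal TF]$, all functions being evaluated at $\CC^k$.

The operator $\mathcal T$ is the transition operator of the finite Markov chain which resamples $W$ given $\CC^k$, and then $\CC^k$ given $W$. This chain preserves the law of $\CC^k$ given $D_k$. From any state it jumps to the isolated vertex $\{k\}$ with positive probability. Hence $\mathcal T^qF\to\mu_k[F]$ as $q\to\infty$, and by iteration
\[
\mu_k[\rho F]\ge\lambda_k\,\mu_k[F].
\]
This is the second part of (\ref{claim}). Finally, take $F(K)=\ind_{K\ne\{k\}}$. Since $\rho(\{k\})=0$, we get $\lambda_k\ge\lambda_k\mu_k[F]$. As $\mu_k[F]<1$, this forces $\lambda_k\ge0$.
\carre

\section{Connections inside a box}\label{app-two}

The following bounds are standard; compare \cite{C}. Let $p\ge p_c$ and let $m\ge1$ be an integer. By \cite{DT},
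\[
\sum_{z\in\partial\Lambda_m}Q[0\lra z\hbox{ in }\Lambda_m]\ge1/d .
\]
By symmetry, every face of $\Lambda_m$ therefore contains a point $z$ with
\begin{equation}\label{wall}
Q[0\lra z\hbox{ in }\Lambda_m]\ge c\,m^{1-d}.
\end{equation}
Reflect in this face and use Harris' inequality. We find that $0\lra2me_j$ in $\Lambda_m\cup\Lambda_m(2me_j)$ with probability at least $c\,m^{2-2d}$. Treating the coordinates one at a time, with one extra open edge when the parity requires it, we obtain
\begin{equation}\label{two}
Q[x\lra y\hbox{ in }\Lambda_{2m}(x)]\ge c\,m^{-2d^2}\qquad\hbox{whenever }|x-y|\le m .
\end{equation}
\carre

\end{document}
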